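\documentclass[12pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\usepackage{fullpage}

\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cB}{\mathcal B}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\bJ}{\mathbf J}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\begin{document}
\title[Absolute continuity for the critical affine recursion]{Absolute continuity of the invariant measure of the critical affine recursion}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\bf Abstract.}
We study the recursion $X_n=A_nX_{n-1}+B_n$ in $\R^d$, with i.i.d.\ coefficients and $A_n>0$, in the critical case $\E\log A_1=0$. Under standard assumptions it has a unique invariant Radon measure. We prove that this measure is absolutely continuous whenever $\E(\log^-A_1)^3<\infty$. No smoothness, entropy or Diophantine condition is needed. In particular, every non-degenerate critical law with finite support has an invariant density, in contrast with Bernoulli convolutions and other contractive recursions. The third moment is sharp: if $A_1$ is a random power of a Pisot number and $B_1$ is a bounded integer, then the measure is singular when this moment is infinite. The proof is a second moment argument for the Fourier transform, based on the local times of the associated random walk.

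\section{Introduction and statement of the main result}

The tails of invariant measures of affine recursions are understood in great detail, see \cite{BDM} and the references there. Much less is known about their local regularity. Damek, Gantert and Kolesko \cite{DGK} proved absolute continuity for the martingale limit of a branching process in random environment, where the smoothing comes from branching. As a motivation they named the affine equation, which has no branching and for which there is no general theory when the coefficients are discrete. We show that in the critical case the question has a general answer, and that it does not depend on arithmetic.

Let $(A,B),(A_1,B_1),(A_2,B_2),\dots$ be i.i.d.\ with values in $(0,\infty)\times\R^d$ and let
\begin{equation}\label{rec}
X_n=A_nX_{n-1}+B_n .
\end{equation}
A nonzero Radon measure $\nu$ on $\R^d$ is \emph{invariant} if $\nu(f)=\int\E f(Ax+B)\,\nu(dx)$ for all Borel $f\ge0$. Throughout the paper we assume that for some $\eps>0$
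\begin{equation}\label{crit}
\E\log A=0,\qquad \P(A=1)<1,\qquad \E\big(|\log A|+\log^+|B|\big)^{2+\eps}<\infty .
\end{equation}
Babillot, Bougerol and \'Elie \cite{BBE} proved that if moreover $\P(Ax+B=x)<1$ for every $x$, then there is an invariant Radon measure $\nu$, unique up to a constant factor; see also \cite{Br}. Its mass is infinite, and its behaviour at infinity is described in \cite{BBD}. Our non-degeneracy assumption is
\begin{equation}\label{nondeg}
\text{no affine hyperplane is almost surely preserved by } x\mapsto Ax+B .
\end{equation}
It excludes a common fixed point, and for $d=1$ it says nothing more. If it fails, the recursion can be restricted to an affine subspace of lower dimension. Our main result is the following.

\begin{theorem}\label{main}
Suppose that \eqref{crit} and \eqref{nondeg} hold and that
\begin{equation}\label{third}
\E(\log^-A)^3<\infty .
\end{equation}
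Then $\nu$ is absolutely continuous. More precisely, $\nu$ is equivalent to the Lebesgue measure restricted to an open set $U$. If $d=1$, then $U$ is a half-line or $\R$.
\end{theorem}

Condition \eqref{third} cannot be weakened. Recall that a Pisot number is a real algebraic integer $\theta>1$ whose other conjugates have modulus less than $1$. Every integer $\theta\ge2$ is an example.

\begin{theorem}\label{sharp}
Let $d=1$ and suppose that \eqref{crit} and \eqref{nondeg} hold. Assume that $A\in\{\theta^k:k\in\Z\}$ for a Pisot number $\theta$, and that $B$ is bounded and integer valued. If \eqref{third} fails, then $\nu$ is singular.
\end{theorem}

Both proofs rest on two formulas, for which we refer to \cite{BBE,BBD}. Fix a base $\theta>1$ and let
$$
S_n=\log_\theta(A_1\cdots A_n),\qquad L=\inf\{n\ge1:S_n<0\},\qquad H=-S_L .
$$
The random map $X_0\mapsto X_L$ is a contraction with a unique stationary law $\eta$, and
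\begin{equation}\label{occ}
\nu(f)=\int\E\Big[\sum_{n=0}^{L-1}f(X_n)\,\Big|\,X_0=x\Big]\,\eta(dx).
\end{equation}
Call the sequence $(A_k,B_k)_{1\le k\le L}$ a \emph{block}. Take independent blocks indexed by $i\ge1$, with corresponding quantities $S^{(i)},L_i,H_i$, and put $\Gamma_i=H_1+\dots+H_i$, $\Gamma_0=0$. Then $\eta$ is the law of the almost surely convergent series
\begin{equation}\label{series}
Y=\sum_{i\ge1}\sum_{k=1}^{L_i}\theta^{-(\Gamma_i+S^{(i)}_k)}B^{(i)}_k
=\sum_{i\ge1}\sum_{k=0}^{L_i-1}\theta^{-(\Gamma_i+S^{(i)}_k)}\frac{B^{(i)}_{k+1}}{A^{(i)}_{k+1}} .
\end{equation}
We call a term $(i,k)$ of the last sum a \emph{step}, and $\Gamma_i+S^{(i)}_k$ its \emph{level}. Block $i$ leads from $\Gamma_i$ down to $\Gamma_{i-1}$. Hence, for $m\le n$:
\begin{equation}\label{reverse}
\parbox{0.85\textwidth}{the blocks $n,n-1,\dots,m+1$, taken in this order and with levels measured from $\Gamma_n$, form a copy of the walk $S$ run until its $(n-m)$-th strict descending ladder time.}
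\end{equation}

If every block is read backwards, the exponents in the first sum of \eqref{series} form Tanaka's construction \cite{Ta} of the walk $-S$ conditioned to stay positive. Since $\eta\le\nu$ by \eqref{occ}, Theorem \ref{main} with $A=\lambda^\zeta$ and $B=1$ gives the following.

\begin{corollary}\label{cond}
Let $\zeta$ be centered and non-constant, with $\E|\zeta|^{2+\eps}<\infty$ and $\E(\zeta^+)^3<\infty$. Let $(R_n)$ be the random walk with increments distributed as $\zeta$, started at $0$ and conditioned to stay positive. Then the law of $\sum_{n\ge0}\lambda^{R_n}$ is absolutely continuous for every $\lambda\in(0,1)$.
\end{corollary}

Walks conditioned to stay positive describe the environment of a critical branching process given survival \cite{AGKV}. For geometric offspring laws the quenched survival probability in such an environment is $(\sum_ne^{-R_n})^{-1}$. By Corollary \ref{cond} it has a density, even if the environment takes only two values. The same series enters the normalization of the infinite valley of Sinai's walk \cite{GPS}.

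Nothing like Theorem \ref{main} is true when $\E\log A<0$. The Bernoulli convolution, for which $A=\lambda$ and $B=\pm1$, is singular if $1/\lambda\in(1,2)$ is a Pisot number \cite{Er39}, and further singular parameters were found recently \cite{OA}. For examples with random $A$ see \cite{BT}. Absolute continuity has been proved for typical parameters \cite{So,Sh,SSS} and for certain algebraic parameters \cite{Va,KK1,KK2}. The closest of these results is the criterion of Kittle and Kogler \cite{KK1}, which allows systems that contract only on average. It requires exponential separation, and the random walk entropy has to be large compared with $|\E\log A|$. Theorem \ref{main} needs neither. For instance, let $B$ be a symmetric sign independent of $A$ and
\begin{equation}\label{example}
\P(A=5)=a,\qquad \P(A=1/5)=1-a .
\end{equation}
The invariant measure is singular for every $a<1/2$ (Remark \ref{ex}), and it is absolutely continuous for $a=1/2$. We do not know of an earlier result on absolute continuity in the critical case with discrete coefficients.

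The mechanism is a hidden branching. For a nearest neighbour walk, the numbers of steps at consecutive levels are governed by a critical branching process with immigration, as in \cite{KKS}. So about $m$ terms of \eqref{series} act on the scale $\theta^{-m}$, against a bounded expected number in the contractive case. This alone is not enough. With probability of order $1/m$ the level $m$ is almost empty, this happens infinitely often, and the law of $Y$ given the walk can be singular. The main task is to show that averaging over the positions of these levels hides them. The statements needed for this are collected in the next section.

\section{Further results}\label{further}

Below, $C$ denotes a finite constant that may change from line to line, and $\N=\{1,2,\dots\}$. Condition \eqref{third} enters through the following classical fact.

\begin{lemma}\label{ladder}
We have $\E H<\infty$. Moreover, $\E H^2<\infty$ if and only if \eqref{third} holds.
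\end{lemma}

\begin{proof}
The ladder heights of a centered walk with finite variance are integrable \cite[XVIII.5]{Fe}. By duality, $V=\sum_{n\ge0}\P(S_n\in\cdot\,,L>n)$ is the renewal measure of the weak ascending ladder heights, so $V([0,y])$ is comparable with $1+y$. Now $\E H^2=\E\int((S_1+y)^-)^2\,V(dy)$, and the integral is comparable with $(S_1^-)^2+(S_1^-)^3$.
\end{proof}

We shall reduce Theorem \ref{main} to the case where
\begin{equation}\label{split}
B/A=b+\sum_{j=1}^d\sigma_jv_j,\qquad \P(v_1,\dots,v_d\text{ are linearly independent})>0 .
\end{equation}
Here $b,v_1,\dots,v_d$ are random vectors and $\sigma_1,\dots,\sigma_d$ are independent symmetric signs, independent of $(A,b,v_1,\dots,v_d)$. Note that \eqref{split} excludes a common fixed point.

\begin{theorem}\label{ladderac}
If \eqref{crit}, \eqref{third} and \eqref{split} hold, then $\eta$ is absolutely continuous.
\end{theorem}

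We prepare the proof. Since $H$ is proportional to $1/\log\theta$, Lemma \ref{ladder} allows us to choose an integer $\theta\ge2$ with
\begin{equation}\label{base}
\E H^2\le\tfrac18\,\E H .
\end{equation}
Choose $\delta\in(0,1)$ such that, with positive probability,
\begin{equation}\label{good}
\delta^2|t|^2\le\sum_{j=1}^d\langle t,v_j\rangle^2\le\delta^{-2}|t|^2\qquad\text{for all }t\in\R^d,
\end{equation}
and put $c=\delta^4/(16d\theta^4)$. A step is \emph{good} if its vectors satisfy \eqref{good}. Let $\ell_m$ be the number of good steps with level in $[m,m+1)$.

The \emph{environment} $\omega$ consists of the values $(A,b,v_1,\dots,v_d)$ of all steps. It determines the levels and the numbers $\ell_m$. We write $\P_\omega$ and $\E_\omega$ for probability and expectation given $\omega$, and $\psi(t,\omega)=\E_\omega e^{i\langle t,Y\rangle}$. Under $\P_\omega$ the signs are independent and symmetric, so \eqref{series} gives
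\begin{equation}\label{product}
|\psi(t,\omega)|=\prod_{\text{steps}}\ \prod_{j=1}^d\big|\cos(\theta^{-y}\langle t,v_j\rangle)\big|,
\end{equation}
where $y$ and $v_j$ are the level and the vectors of the step.

\begin{remark}\label{ex}
Consider the example \eqref{example}, with $\theta=5$. If $a<1/2$, the characteristic function of the invariant law at $2\pi5^n$ is $\E\prod_{k\ge0}\cos(2\pi5^{n+S_k})$. The factors with $S_k\ge-n$ equal $1$, so by the strong Markov property this number does not depend on $n\ge0$. It is positive, because all factors are positive and $S_k$ tends to $-\infty$ linearly. The law is of pure type, hence singular.

If $a=1/2$, then \eqref{split} holds with $b=0$, $v_1=1/A$, and $\Gamma_n=n$. Call $n$ a cut if no step of the first $n$ blocks has level above $n$. By \eqref{reverse} this has probability $1/(n+1)$, so the cuts form a recurrent renewal process. At a cut, $\psi(2\pi5^n,\omega)$ equals $\psi(2\pi,\cdot)>0$ evaluated at the environment of the blocks $n+1,n+2,\dots$ These values form a stationary sequence, so they do not tend to $0$. By the Jessen--Wintner theorem the law of $Y$ under $\P_\omega$ is singular for almost every $\omega$. Thus, unlike in \cite{DGK}, one cannot argue in a fixed environment.
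\end{remark}

We therefore use two independent environments. The following analytic lemma is a variant of the counting argument of Erd\H os \cite{Er40}. It shows that only the levels that are almost empty in both environments matter.

\begin{lemma}\label{fourier}
For almost all environments $\omega,\omega'$, with numbers of good steps $\ell_m,\ell'_m$,
$$
\int_{\R^d}|\psi(t,\omega)\psi(t,\omega')|\,dt\le\exp\big(\theta^d\Sigma\big),\qquad\text{where }\ \Sigma=\sum_{m\ge1}e^{-c(\ell_m+\ell'_m)} .
$$
\end{lemma}

\begin{proof}
Let $n_m=\ell_m+\ell'_m$. Define $q_m(t)\ge0$ by letting $q_m(t)^2$ be the sum of $\sum_j\sin^2(\theta^{-y}\langle t,v_j\rangle)$ over the good steps of both environments with level $y\in[m,m+1)$. Since $|\cos x|\le\exp(-\frac12\sin^2x)$, the integrand is at most $\exp(-\frac12\sum_{m\ge1}q_m^2)$ by \eqref{product}. By Minkowski's inequality $q_m(t-t')\le q_m(t)+q_m(t')$. Since $\sin^2x\ge x^2/2$ for $|x|\le1$, \eqref{good} gives
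\begin{equation}\label{qlow}
q_m(t)^2\ge\tfrac12\,n_m\delta^2\theta^{-2m-2}|t|^2\qquad\text{for }|t|\le\delta\theta^m .
\end{equation}
Let $I_m$ be the supremum of $\int_Q\exp(-\frac12\sum_{k=1}^mq_k^2)\,dt$ over all cubes $Q$ of side $s_m=\delta\theta^m/\sqrt d$. Then $I_0\le1$.

Fix $m\ge1$ and such a cube $Q$, and let $E=\{t\in Q:q_m(t)^2<2cn_m\}$. If $t,t'\in E$, then $n_m>0$ and $q_m(t-t')^2\le8cn_m$. By \eqref{qlow} and the choice of $c$, $|t-t'|\le s_{m-1}$. So $E$ lies in a single cube of side $s_{m-1}$. On $Q\setminus E$ we have $\exp(-\frac12q_m^2)\le e^{-cn_m}$, and $Q$ is a union of $\theta^d$ cubes of side $s_{m-1}$. Therefore
$$
I_m\le(1+\theta^de^{-cn_m})I_{m-1},
$$
and the claim follows on letting $m\to\infty$.
\end{proof}

To handle $\Sigma$ we add some randomness. \emph{Mark} each good step with probability $1-e^{-c}$, independently of everything else. Let $\cB$ be the set of $m\in\N$ such that no marked step has its level in $[m,m+1)$. Then
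\begin{equation}\label{bare}
\text{under $\P_\omega$ the events $\{m\in\cB\}$ are independent, with probabilities $e^{-c\ell_m}$.}
\end{equation}
The sets $\N\cap(\Gamma_{i-1},\Gamma_i]$, $i\ge1$, are disjoint and cover $\N$. Let $\cJ$ be the family of those that meet $\cB$.

A \emph{chain} is a finite sequence $\bJ=(J_1,\dots,J_k)$ of disjoint, nonempty, finite intervals of $\N$, listed from left to right. It is determined by its \emph{lengths} $h_j=|J_j|$ and its \emph{gaps} $r_j=\min J_j-\max J_{j-1}\ge1$, where $\max J_0=0$. We call a random family $\cJ$ of disjoint finite intervals of $\N$ \emph{thin} if there is $p:\N\to[0,\infty)$ such that
\begin{equation}\label{thin}
\sum_{h\ge1}h\,p(h)<\infty\qquad\text{and}\qquad\P(\bJ\subset\cJ)\le\prod_{j=1}^k\frac{p(h_j)}{r_j}\quad\text{for every chain }\bJ .
\end{equation}
The two key steps are the following theorems, proved in Sections \ref{secthin} and \ref{secoverlap}.

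\begin{theorem}\label{isthin}
Under the assumptions of Theorem \ref{ladderac}, the family $\cJ$ defined above is thin.
\end{theorem}

\begin{theorem}\label{overlap}
Let $\cJ$ be any thin family and let $\cV$ be the union of its intervals. For all $z,\kappa>0$ there is an event $G$, determined by $\cJ$, with $\P(G)\ge1-\kappa$ and
$$
\E\big[(1+z)^{|\cV\cap\cV'|};\,G\cap G'\big]<\infty,
$$
where $(\cV',G')$ is an independent copy of $(\cV,G)$.
\end{theorem}

\begin{remark}
Theorem \ref{overlap} is modelled on the coin tossing problem of Harris and Keane \cite{HK}, in which a coin is biased at the times of a hidden renewal process. Levin, Pemantle and Peres \cite{LPP} showed that, for every bias, the law of the tosses is absolutely continuous with respect to that of a fair coin if the renewal probabilities are $O(1/n)$. Here there is no renewal structure, and the points are replaced by intervals whose lengths have only a first moment, so we need a different proof.
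\end{remark}

\begin{proof}[Proof of Theorem \ref{ladderac}]
Fix $\kappa>0$ and take $G$ from Theorems \ref{isthin} and \ref{overlap}, with $1+z=\exp(2\theta^d)$. Let $G_0=\{\omega:\P_\omega(G)\ge1/2\}$. Then $\P(G_0)\ge1-2\kappa$.

Take two independent copies of the whole construction, let $N=|\cB\cap\cB'|$, and condition on $\omega,\omega'\in G_0$. By \eqref{bare}, $N$ is a sum of independent indicators with mean $\Sigma$. If $32\le\Sigma<\infty$, Chebyshev's inequality shows that $N\ge\Sigma/2$ with probability at least $7/8$. If $\Sigma=\infty$, then $N=\infty$ almost surely. Since $G\cap G'$ has conditional probability at least $1/4$, in all cases
$$
\exp(\theta^d\Sigma)\le\exp(32\theta^d)+8\,\E\big[(1+z)^N;\,G\cap G'\,\big|\,\omega,\omega'\big].
$$
The right-hand side is integrable, because $\cB\subset\cV$. Let $\eta_0=\P(Y\in\cdot\,,\ \omega\in G_0)$. Its Fourier transform is $\widehat\eta_0(t)=\E[\psi(t,\omega);\omega\in G_0]$, so by Lemma \ref{fourier}
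$$
\int_{\R^d}|\widehat\eta_0(t)|^2\,dt\le\E\big[\exp(\theta^d\Sigma);\ \omega,\omega'\in G_0\big]<\infty .
$$
Hence $\eta_0$ is absolutely continuous, and the singular part of $\eta$ has mass at most $2\kappa$. Since $\kappa$ is arbitrary, the theorem follows.
\end{proof}

The reduction to \eqref{split} uses a known device: one conditions on the linear parts of words in order to obtain a random convolution, see \cite{GSSY,SSS}.

\begin{proof}[Proof of Theorem \ref{main}]
\emph{Absolute continuity.} Write $g_n(x)=A_n(x+Q_n)$, where $Q_n=B_n/A_n$. Then
$$
g_2g_1(x)-g_1g_2(x)=A_1A_2\Delta,\qquad \Delta=Q_1(1-A_2^{-1})-Q_2(1-A_1^{-1}).
$$
Suppose that $\langle\Delta,u\rangle=0$ almost surely for some $u\ne0$. Fixing a typical value of $(A_2,Q_2)$ with $A_2\ne1$, we get $\langle Q_1,u\rangle=\gamma(1-A_1^{-1})$ almost surely, for a constant $\gamma$. Then the hyperplane $\langle x,u\rangle=-\gamma$ is preserved, contrary to \eqref{nondeg}. It follows that $d$ independent copies of $\Delta$ are linearly independent with positive probability.

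Now compose $g_1,\dots,g_{2d}$, applying the pair $g_{2j-1},g_{2j}$ in an order chosen by an independent sign $\sigma_j$. The signs do not change the law of the composition. Its coefficients have the form \eqref{split}, with $v_1,\dots,v_d$ positive multiples of independent copies of $\Delta$, and they satisfy \eqref{crit} and \eqref{third}. By Theorem \ref{ladderac} and \eqref{occ}, the invariant Radon measure of the composition is absolutely continuous. But $\nu$ is invariant for the composition too, so by uniqueness $\nu$ has a density $f$.

\emph{Positivity.} Let $D=\{f>0\}$. Let $\cS$ be the set of maps $g(x)=ax+b$, $a>0$, for which $g(D)\setminus D$ is Lebesgue null. It is a semigroup. It is closed in the affine group, because $g\mapsto\mathbf 1_{g(D)}$ is continuous into $L^1_{\rm loc}$. By invariance of $\nu$, $g_1\in\cS$ almost surely. In particular $\cS$ contains both contractions and expansions.

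Let $g,h\in\cS$ have ratios $a<1<a'$ and fixed points $y,y'$. We claim that $\cS$ contains the translations by $s(y-y')$ for all $s\ge1$. We may assume that $y=0$. Let $n,m\to\infty$ along a sequence for which $a^na'^m\to1$. Then $g^nh^m$ tends to $\tau(x)=x-y'$, so $\tau\in\cS$. If also $ka^n\to s-1$, then $g^n\tau^kh^m(x)\to x-sy'$, which proves the claim.

The differences $y-y'$ span $\R^d$. Otherwise all these fixed points would lie in one hyperplane, which would be preserved by every element of $\cS$ with ratio different from $1$. Composing with a contraction, we see that it would be preserved by the remaining elements as well, contrary to \eqref{nondeg}. So $\cS$ contains the translations by all vectors of $W=\{\sum_js_ju_j:s_j>1\}$, for some basis $u_1,\dots,u_d$. By Fubini's theorem there is $x\in D$ such that $f>0$ almost everywhere on $x+W$. Put
$$
U=\bigcup_{g\in\cS}g(x+W).
$$
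This set is open, $g(U)\subset U$ for $g\in\cS$, and $f>0$ almost everywhere on $U$, since countably many of the sets $g(x+W)$ cover $U$. For $d=1$ it is a half-line or $\R$.

It remains to show that $\nu(U^c)=0$. Let $\eta$ be the ladder law of the original recursion. The map $X_0\mapsto X_L$ sends the restriction $\eta|_U$ to a measure on $U$ that has the same mass and is dominated by $\eta$. So $\eta|_U$ is stationary, and $\eta(U)\in\{0,1\}$. Let $X_0$ have law $\eta$. If $\eta(U)=0$, then $X_L\notin U$, hence $X_n\notin U$ for all $n\le L$, and \eqref{occ} gives $\nu(U)=0$, which is false. So $\eta(U)=1$, all $X_n$ lie in $U$, and $\nu(U^c)=0$.
\end{proof}

\begin{remark}
There is no $q>1$ such that the density is always locally in $L^q$. Replace $5$ by a number $\theta>1$ in \eqref{example} and let $a=1/2$. The map $g(x)=x/\theta+1$ has probability $1/4$, so $\nu(g^nI)\ge4^{-n}\nu(I)$ for every bounded interval $I$. By H\"older's inequality, $f\in L^q_{\rm loc}$ forces $\theta^{1-1/q}\le4$.
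\end{remark}

\section{Proof of Theorem \ref{isthin}}\label{secthin}

We begin with two estimates for the walk $S$, which under $\P_x$ starts from $x$. Let
$$
T_a=\inf\{n\ge0:S_n<a\},\qquad T^+_a=\inf\{n\ge0:S_n\ge a\}.
$$
Lorden's inequality \cite{Lo}, applied to the ladder heights, and \eqref{base} give
\begin{equation}\label{lorden}
\E_x[a-S_{T_a}]\le\E H^2/\E H\le1/8\qquad\text{for }x\ge a .
\end{equation}
We also use the gambler's ruin estimate \cite[Theorem 5.1.7]{LL}, valid for every non-degenerate centered walk with finite variance. For $x<y$ and $r\ge1$,
\begin{equation}\label{ruin}
\P_x(T_{y-r}<T^+_y)\le C\,\frac{1+y-x}r,\qquad\text{and}\qquad \P_x(T_{y-r}<T^+_y)\ge\frac{y-x}{Cr}\ \text{ if }1\le y-x\le r .
\end{equation}

The steps of $S$ are marked as in Section \ref{further}. The pairs formed by an increment and its mark are i.i.d., and a step is marked with some probability $\pi_0>0$. We say that an interval is \emph{marked before} time $T$ if it contains $S_n$ for some $n<T$ such that the step from $n$ to $n+1$ is marked.

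\begin{lemma}\label{one}
There is $C_0\ge1$ such that for all $x\ge a$ and $r\ge1$
$$
\P_x\big([a,a+\tfrac12)\text{ is not marked before }T_{a-r}\big)\le C_0/r .
$$
\end{lemma}

\begin{proof}
We may take $a=0$. Let $\phi$ be the supremum of the probability over $x\ge0$. By \eqref{lorden}, $S_{T_{1/2}}\in[0,\frac12)$ with probability at least $3/4$. So the interval is marked before $T_0$ with probability at least $3\pi_0/4$. After $T_0$ the walk either returns to $[0,\infty)$ before $T_{-r}$, or it does not. By \eqref{ruin} and \eqref{lorden} the second case has probability at most $C/r$. The strong Markov property gives $\phi\le(1-3\pi_0/4)\phi+C/r$.
\end{proof}

For $h\in\N$, say that $[0,h)$ is \emph{covered} before $T$ if each of the $2h$ intervals $[\frac u2,\frac{u+1}2)$, $0\le u<2h$, is marked before $T$. A direct union bound would give $h^2$ in the next lemma. The linear bound is what leads to the third moment.

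\begin{lemma}\label{many}
For all $h\in\N$ and $r\ge1$,
$$
\P_0\big([0,h)\text{ is not covered before }T_{-r}\big)\le Ch/r .
$$
\end{lemma}

\begin{proof}
Let $K=4C_0$. We may assume that $r>Kh$. Let $\phi$ be the supremum over $x\ge h$ of the same probability under $\P_x$. Start from $x\ge h$. By Lemma \ref{one}, $[0,h)$ fails to be covered before $T_{-Kh}$ with probability at most $2h\cdot C_0/(Kh)=1/2$. By \eqref{ruin} and \eqref{lorden}, the probability that the walk does not return to $[h,\infty)$ between $T_{-Kh}$ and $T_{-r}$ is at most $Ch/r$. Hence $\phi\le\phi/2+Ch/r$. Finally, the probability in the statement is at most $\phi+\P_0(T_{-r}<T^+_h)$, and we apply \eqref{ruin} once more.
\end{proof}

\begin{proof}[Proof of Theorem \ref{isthin}]
Let $0=\tau_0<\tau_1<\dots$ be the strict descending ladder times of $S$. For $r,h\in\N$ put
$$
\rho(r,h)=\sum_{n\ge0}\P_0\big(-S_{\tau_n}\in(r-2,r),\ [0,h+1)\text{ is not covered before }\tau_n\big).
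$$
The expected number of ladder points in an interval of length $2$ is bounded. If $r\ge3$, every $\tau_n$ that contributes satisfies $\tau_n\ge T_{2-r}$. So the strong Markov property at $T_{2-r}$ and Lemma \ref{many} give
\begin{equation}\label{rho}
\rho(r,h)\le Ch/r .
\end{equation}
For $r\le2$ the same bound holds because $\rho$ is bounded.

Fix a chain with intervals $J_j=\{a_j,\dots,b_j\}$, and let $b_0=0$. If $\bJ\subset\cJ$, there are indices $0=i_0<i_1<\dots<i_k$ with
$$
\Gamma_{i_j-1}\in[a_j-1,a_j),\qquad\Gamma_{i_j}\in[b_j,b_j+1),
$$
and each $J_j$ contains some $m\in\cB$. Measured from $\Gamma_{i_j-1}$, the interval $[m,m+1)$ lies in $[0,h_j+1)$, and it contains one of the intervals $[\frac u2,\frac{u+1}2)$. Hence, for every $j$:
\begin{itemize}
\item[(a)] $h_j-1<H_{i_j}<h_j+1$;
\item[(b)] the walk formed as in \eqref{reverse} by the blocks $i_j-1,\dots,i_{j-1}+1$ descends by an amount in $(r_j-2,r_j)$ and does not cover $[0,h_j+1)$.
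\end{itemize}
For fixed indices these $2k$ events depend on disjoint sets of blocks, so they are independent. Summing over the numbers $i_j-i_{j-1}-1\ge0$, we obtain
$$
\P(\bJ\subset\cJ)\le\prod_{j=1}^k\P(|H-h_j|<1)\,\rho(r_j,h_j).
$$
By \eqref{rho}, the second part of \eqref{thin} holds with $p(h)=Ch\,\P(|H-h|<1)$. Finally, $\sum_hh\,p(h)\le C\,\E(H+1)^2<\infty$ by Lemma \ref{ladder}.
\end{proof}

\section{Integrability of the overlap}\label{secoverlap}

This section contains the proof of Theorem \ref{overlap}. For a chain $\bJ$ write
$$
s(\bJ)=\sum_jh_j,\qquad \Pi(\bJ)=\prod_jr_j .
$$
The main point is that a thin family contains no long chain with small gaps.

\begin{lemma}\label{sparse}
If $\cJ$ is thin, then for every $\Lambda>0$
$$
\sup_{\bJ\subset\cJ}\big(\Lambda s(\bJ)-\log\Pi(\bJ)\big)<\infty\qquad\text{almost surely.}
$$
\end{lemma}

\begin{proof}
A union bound over chains is too weak when $\Lambda$ is large. We use instead that one bad chain has many subchains, and we count these separately on each dyadic scale.

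Choose $\alpha\in(0,1]$ with $10\alpha\sum_hh\,p(h)\le1$, and let $M\in\N$. Below, $q$ runs over $1,2,4,8,\dots$ Put
$$
\beta_q(h)=\frac{\alpha h}q\,\mathbf 1_{\{h\le q<2^Mh\}},\qquad w_q(r)=\min\Big\{1,\Big(\frac{2q}{\log r}\Big)^2\Big\},\qquad Z_q=\sum_{\emptyset\ne\bJ\subset\cJ}\ \prod_j\beta_q(h_j)w_q(r_j),
$$
where $w_q(1)=1$. Comparison with an integral gives $\sum_{r\ge1}w_q(r)/r\le5q$. So by \eqref{thin}
$$
\E Z_q\le\sum_{k\ge1}\gamma_q^k,\qquad\text{where }\ \gamma_q=5\alpha\sum_{h:\,h\le q<2^Mh}h\,p(h)\le\frac12 .
$$
Each $h$ occurs for exactly $M$ values of $q$. Hence $\sum_q\gamma_q<\infty$, and $\sum_qZ_q<\infty$ almost surely.

Fix a nonempty chain $\bJ\subset\cJ$ and let $s=s(\bJ)$. Consider a subchain, and let $J_u,J_v$ be consecutive members of it, with $u=0$ if $J_v$ is the first. The corresponding gap of the subchain is
$$
r'=\sum_{u<j\le v}r_j+\sum_{u<j<v}(h_j-1)\le(1+s')\max_{u<j\le v}r_j,\qquad\text{where }s'=\sum_{u<j<v}h_j .
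$$
So $\frac12\log r'$ is at most the larger of $\log(1+s')$ and $\max_{u<j\le v}\log r_j$. If $y=\log(1+s')>q$, then $\log(y/q)\le y-q\le e^{y-q}-1\le s'e^{-q}$. Therefore
$$
-\log w_q(r')=2\log^+\frac{\log r'}{2q}\le2\sum_{u<j\le v}\log^+\frac{\log r_j}q+2s'e^{-q}.
$$
Consequently, for every subchain the product of $w_q$ over its gaps is at least $e^{-\Delta_q}$, where
$$
\Delta_q=2\sum_j\log^+\frac{\log r_j}q+2se^{-q}.
$$
Summing over all subchains, including the empty one, we get
$$
1+Z_q\ge e^{-\Delta_q}\prod_j\big(1+\beta_q(h_j)\big).
$$
Since $\beta_q\le1$, this implies $\frac12\sum_j\beta_q(h_j)\le Z_q+\Delta_q$. Multiply by $q$ and sum over $q<2^Ms$:
\begin{equation}\label{sumq}
\frac{\alpha M}2\,s\le\sum_{q<2^Ms}qZ_q+\sum_qq\Delta_q .
\end{equation}
For $x\ge0$ we have $\sum_qq\log^+(x/q)\le\sum_{q<x}\sqrt{qx}\le4x$, and also $\sum_qqe^{-q}\le1$. So the last sum in \eqref{sumq} is at most $8\log\Pi(\bJ)+2s$. Let $K$ be the sum of $qZ_q$ over the finitely many $q$ with $Z_q>2^{-M-1}$. It is almost surely finite and does not depend on $\bJ$. Since $\sum_{q<2^Ms}q<2^{M+1}s$, the first sum in \eqref{sumq} is at most $K+s$. Thus
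$$
\Big(\frac{\alpha M}2-3\Big)s(\bJ)\le K+8\log\Pi(\bJ)\qquad\text{for all }\bJ\subset\cJ .
$$
As $\alpha$ does not depend on $M$, the lemma follows by taking $M$ large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{overlap}]
Let $C_1=\max\{1,\sup_hp(h)\}$. Choose $\Lambda$ so large that $\gamma=8C_1e^{-\Lambda}$ satisfies
\begin{equation}\label{gamma}
\gamma\le\frac12,\qquad z\gamma^2\sum_{r\ge1}r^{-3/2}<1 .
\end{equation}
By Lemma \ref{sparse} there is a constant $K$ such that the event
$$
G=\big\{e^{\Lambda s(\bJ)}\le K\,\Pi(\bJ)^{1/4}\text{ for all chains }\bJ\subset\cJ\big\}
$$
has probability at least $1-\kappa$.

Fix a nonempty set $F=\{m_1<\dots<m_n\}\subset\N$ and let $\Pi(F)=\prod_i(m_i-m_{i-1})$, where $m_0=0$. Call a chain a \emph{cover} of $F$ if its union contains $F$ and each of its intervals meets $F$. If $F\subset\cV$, then $\cJ$ contains a cover of $F$.

Let $\bJ$ be a cover and $s=s(\bJ)$, so that $s\ge n$. The cover is determined by its lengths, which form a composition of $s$, and by the ranks of the points of $F$ among the $s$ points of its union. So there are at most $4^s$ covers with a given $s$. Moreover,
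$$
\Pi(F)\le2^s\,\Pi(\bJ).
$$
Indeed, the union of $\bJ$ is a set with product of successive differences $\Pi(\bJ)$. Deleting one point multiplies this product by at most $2$, since $x+y\le2xy$ for $x,y\in\N$.

Only covers that satisfy the inequality defining $G$ can occur on $G$. Hence by \eqref{thin}
$$
\P(F\subset\cV,\,G)\le K\sum_{\text{covers }\bJ}(C_1e^{-\Lambda})^{s(\bJ)}\,\Pi(\bJ)^{-3/4}\le K\,\Pi(F)^{-3/4}\sum_{s\ge n}\gamma^s\le2K\gamma^n\,\Pi(F)^{-3/4}.
$$
Expanding $(1+z)^{|\cV\cap\cV'|}$ as a sum over the finite subsets of $\cV\cap\cV'$, we conclude that
\begin{align*}
\E\big[(1+z)^{|\cV\cap\cV'|};\,G\cap G'\big]&=\sum_Fz^{|F|}\,\P(F\subset\cV,\,G)^2\\
&\le1+4K^2\sum_{n\ge1}\Big(z\gamma^2\sum_{r\ge1}r^{-3/2}\Big)^n,
\end{align*}
which is finite by \eqref{gamma}.
\end{proof}

\section{Proof of Theorem \ref{sharp}}

We now take the Pisot number $\theta$ as the base, so that $S$ is integer valued and $H\ge1$. By Lemma \ref{ladder}, $\E H<\infty$ and $\E H^2=\infty$. For $m<n$ let
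$$
D_{m,n}=\max_{m<i\le n}\ \max_{0\le k<L_i}\big(\Gamma_i+S^{(i)}_k\big)-\Gamma_n\ge0,\qquad D_n=D_{0,n}.
$$
No exponent in \eqref{series} lies strictly between $\Gamma_n+D_n$ and $\Gamma_{n+1}$ when the first number is smaller than the second. We first show that long gaps of this kind keep occurring.

\begin{lemma}\label{gaps}
For every $K>0$, with positive probability $H_{n+1}\ge D_n+K\log n$ for infinitely many $n$.
\end{lemma}

\begin{proof}
By \eqref{reverse}, $D_n$ is distributed as the maximum of $S$ up to its $n$-th strict descending ladder time. By \eqref{ruin}, the walk enters $(-\infty,-n)$ before $[\log n,\infty)$ with probability at least $\log n/(Cn)$, and it does so at a ladder time. By \eqref{ruin} applied to $-S$, each of the following $n$ ladder excursions rises by $n$ or more with probability at most $C/n$. Hence, for large $n$,
\begin{equation}\label{low}
\P(D_n\le\log n)\ge\frac{\log n}{Cn}.
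\end{equation}
Let $\phi_n(y)=\P(H\ge y+K\log n)$ and $N_k=\sum_{n=1}^k\phi_n(D_n)$. Since $\E H^2=\infty$,
$$
\sum_n\frac{\log n}n\,\P\big(H\ge(K+1)\log n\big)=\infty,
$$
so $\E N_k\to\infty$ by \eqref{low}. For $m<n$ we have $D_n\ge D_{m,n}$ and therefore $\phi_n(D_n)\le\phi_{n-m}(D_{m,n})$. The variable $D_{m,n}$ is independent of $D_m$ and distributed as $D_{n-m}$. It follows that
$$
\E N_k^2\le\E N_k+2(\E N_k)^2 .
$$
By the Paley--Zygmund inequality, $\sum_n\phi_n(D_n)=\infty$ with positive probability. Since $\phi_n(D_n)$ is the conditional probability of $\{H_{n+1}\ge D_n+K\log n\}$ given the first $n$ blocks, L\'evy's conditional Borel--Cantelli lemma completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}]
Write $\|x\|$ for the distance from $x$ to $\Z$. As $\theta$ is a Pisot number, there is $\varrho\in[1/\theta,1)$ with $\|\theta^j\|\le C\varrho^j$ for $j\ge0$. Choose $K$ with $K\log(1/\varrho)\ge14$. Since $\P(L>n)\le Cn^{-1/2}$ \cite[XII.7]{Fe} and $\E H<\infty$, almost surely $L_i\le C'i^3$ and $\Gamma_i\le C'i$ for all $i$. Here and below $C'$ is a finite random constant.

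Let $n$ be large, with $H_{n+1}\ge D_n+K\log n$, and put
$$
m=\Gamma_n+D_n+\lceil\tfrac K2\log n\rceil .
$$
Then $n\le m\le\Gamma_{n+1}\le C'n$. Consider the first sum in \eqref{series}. The terms of the first $n$ blocks and the last term of block $n+1$ have exponents at most $\Gamma_n+D_n$, and there are at most $C'n^4$ of them. After multiplication by $\theta^m$, each is within $C\varrho^{(K/2)\log n}$ of an integer. Every other term belongs to a block $i\ge n+1$ and has exponent at least $\Gamma_{n+1}+i-n-2$. Since $B$ is bounded,
$$
\|\theta^mY\|\le C'n^4\varrho^{(K/2)\log n}+C'n^3\theta^{-(K/2)\log n}\le C'n^{-3}\le m^{-2}.
$$
By Lemma \ref{gaps}, $\eta$ gives positive mass to the set of $x$ with $\|\theta^mx\|\le m^{-2}$ for infinitely many $m$. By the Borel--Cantelli lemma this set is Lebesgue null. So $\eta$ is not absolutely continuous.

The map $X_0\mapsto X_L$ sends the absolutely continuous part of $\eta$ to an absolutely continuous measure that has the same mass and is dominated by $\eta$. So this part is stationary, and by uniqueness it vanishes. Finally, $(A,B)$ takes countably many values, so by \eqref{occ} the measure $\nu$ is a countable weighted sum of affine images of $\eta$. Hence $\nu$ is singular.
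\end{proof}

\end{document}
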